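\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ic}{{\bf i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\title{On the reachable set for the heat equation\\ in an arbitrary smooth domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the reachable set of the heat equation with square integrable Dirichlet controls on the boundary of any smooth bounded domain $\Omega\subset\R^d$. A state is reachable if and only if it is an integral over $\partial\Omega$ of translates of functions in one explicit weighted Bergman space, and the least norm of a control is comparable to the least norm of such a representation. Modulo functions analytic on $\overline\Omega$, the reachable set is a single Bergman--Sobolev space on the part of $\{x+\ic y,\ |y|<\operatorname{dist}(x,\R^d\setminus\Omega)\}$ close to $\partial\Omega$. We also describe the states reachable near an arbitrary compact set, and show that entire potentials of any size leave the reachable set unchanged. The proofs combine an energy identity in $\C^d$, a $\bar\partial$ problem and a Wick rotation along the normal rays.
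\end{abstract}

\section{Introduction}

{\bf Setting.} Let $d\geq2$ and $T>0$. Let $\Omega\subset\R^d$ be a bounded domain of class $C^\infty$, with outward normal $n$ and surface measure $\sigma$. We study the control system
\begin{equation}\label{Heat}
\left\{\begin{array}{ll}
\partial_tu-\Delta u=0&\hbox{ in }(0,T)\times\Omega,\\
u=v&\hbox{ on }\Sigma=(0,T)\times\partial\Omega,\\
u(0,\cdot)=0&\hbox{ in }\Omega.
\end{array}\right.
\end{equation}
All functions are complex valued. For $v\in L^2(\Sigma)$, there is a unique solution $u\in C([0,T];H^{-1}(\Omega))$ in the sense of transposition, see \cite{TW}. The reachable set
$$
\RR=\{u(T)\ |\ u\hbox{ solves \eqref{Heat} for some }v\in L^2(\Sigma)\}
$$
is a Hilbert space, where $\norm{f}_\RR$ is the least norm of a control producing $f$. Since \eqref{Heat} is null-controllable in any time \cite{LR,FI}, changing $T$ leaves $\RR$ unchanged and gives an equivalent norm \cite{Seidman}.

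We write points of $\C^d$ as $z=x+\ic y$ and set $z^2=\sum z_j^2$. For an open set $O\subset\R^d$, let $\delta=\delta_O$ be the signed distance to $\partial O$, positive in $O$, and define
$$
O_r=\{0<\delta<r\},\qquad \E(O)=\{|y|<\delta(x)\},\qquad \E_r(O)=\{|y|<\delta(x)<r\}.
$$
A smooth solution of the heat equation on $(0,T]\times O$ is called \emph{caloric in $O$}. Throughout,
$$
\nu=\frac{d-1}{2},\qquad m=d+1.
$$

For an interval, $\E(\Omega)$ is a square. Dard\'e and Ervedoza \cite{DE} proved that all functions holomorphic near its closure are reachable, and $\RR$ is now known exactly in that case \cite{Orsoni,KNT,HO}. The corresponding question for a general domain of $\R^d$ is stated as open in \cite{SW,ETS}.

\medskip
\noindent{\bf Main results.} Fix $\varrho>0$ such that, for all $p\in\partial\Omega$, the closed ball of radius $2\varrho$ centered at $p+2\varrho\,n(p)$ does not meet $\Omega$. Set $c_p=p+\varrho\,n(p)$. For $R>0$, let $\A(R)$ be the space of holomorphic functions on
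$$
\mathcal U(R)=\{x+\ic y\in\C^d,\ |y|<|x|-\varrho<R\}
$$
such that
\begin{equation}\label{Def-A}
\norm{F}_{\A(R)}^2=\int_{\mathcal U(R)}|F(x+\ic y)|^2\,\frac{dx\,dy}{(|x|-\varrho)^{\nu}}<\infty .
\end{equation}
Our main theorem, proved in Section \ref{Sec-Main}, is the following.

\begin{theorem}\label{Thm-Main}
There exists $R_0>\operatorname{diam}\Omega$ with the following property. For each $R\geq R_0$, a function $f$ belongs to $\RR$ if and only if there exists $F\in L^2(\partial\Omega;\A(R))$ such that
\begin{equation}\label{Rep}
f(x)=\int_{\partial\Omega}F(p)(x-c_p)\,d\sigma(p),\qquad x\in\Omega .
\end{equation}
Moreover, $\norm{f}_\RR$ is equivalent to the infimum of $\norm{F}_{L^2(\partial\Omega;\A(R))}$ over all such $F$.
\end{theorem}

The domain need not be convex or simply connected, and its boundary need not be analytic. For $d=1$, the weight in \eqref{Def-A} disappears and \eqref{Rep} becomes a sum of two Bergman functions on truncated sectors. Theorem \ref{Thm-Main} is thus the counterpart, for every smooth domain and every dimension, of the characterization found by Orsoni \cite{Orsoni} and by Kellay, Normand and Tucsnak \cite{KNT}.

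The next result involves no decomposition over the boundary. It identifies the singularities that reachable states can have at $\partial\Omega$. For $\gamma\in\{0,\nu\}$ and $F$ holomorphic in $\E_r(O)$, set
\begin{equation}\label{Def-Norm}
\norm{F}_{\gamma,r}^2=\sum_{|\alpha|\leq m}\int_{\E_r(O)}|\partial^\alpha F(x+\ic y)|^2\,\frac{(\delta(x)-|y|)^{2m-\nu+\gamma}}{\delta(x)^{\nu}}\,dx\,dy .
\end{equation}
Let $\mathscr B_r$ be the space of real analytic functions $f$ on $\Omega$ which extend holomorphically to $\E_r(\Omega)$ with $\norm{f}_{0,r}<\infty$. Let $C^\omega(\overline\Omega)$ be the space of functions which are real analytic near $\overline\Omega$.

\begin{theorem}\label{Thm-Mod}
For all small $r>0$, we have $\RR\subset\mathscr B_r\subset\RR+C^\omega(\overline\Omega)$. In particular,
$$
\RR+C^\omega(\overline\Omega)=\bigcup_{r>0}\mathscr B_r .
$$
\end{theorem}

If one accepts an arbitrarily small change of the domain, as in \cite{DE}, then no regularity is needed and the integral \eqref{Rep} becomes a finite sum.

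\begin{theorem}\label{Thm-Compact}
Let $K\subset\R^d$ be compact and let $f$ be defined near $K$. The following are equivalent.
\begin{itemize}
\item[(i)] Near $K$, $f=u(T)$ for some $u$ which is caloric near $K$ and vanishes for small $t$.
\item[(ii)] Near $K$, $f=f_1+\dots+f_J$, where $f_j$ is holomorphic in $\{|y|<\operatorname{dist}(x,C_j)\}$ and the $C_j$ are closed balls disjoint from $K$.
\item[(iii)] The same holds with compact convex sets $C_j$ disjoint from $K$.
\end{itemize}
\end{theorem}

Formula \eqref{Rep} shows that $\RR$ is stable under multiplication by entire functions. This gives the reachable set of a large class of other equations.

\begin{theorem}\label{Thm-Potential}
Let $\mathbb B\subset\C^d$ be an open ball containing the closures of the sets $c_p+\mathcal U(R_0)$, $p\in\partial\Omega$, and let $q\in C([0,T];H^\infty(\mathbb B))$. Consider the equation $\partial_tu-\Delta u=qu$ in $\Omega$ with Dirichlet controls in $L^2(\Sigma)$. Its reachable set at time $T$, from any initial datum in $H^{-1}(\Omega)$, is equal to $\RR$.
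\end{theorem}

All four theorems rest on one result, which relates \eqref{Def-Norm} to the real quantity
$$
N_\gamma(u;D)^2=\int_0^T\!\!\int_D\big(|u|^2+|\nabla u|^2\big)\,\delta^{1+\gamma}\,dx\,dt,\qquad D\subset O .
$$
We need it in two geometries, each with a length $\ell$:
\begin{itemize}
\item[(I)] $O=\Omega$, and $\ell>0$ is small enough, depending on $\Omega$.
\item[(II)] $O$ is the complement of a smooth compact convex body, $\varrho>0$ is such that $\delta$ is smooth on $\{\delta>-\varrho\}$, and $\ell\geq\varrho$ is arbitrary.
\end{itemize}
The constants hidden in $\lesssim$ and $\asymp$ may depend on $T$, on the geometry and on fixed lengths such as $\ell$ and $R$.

\begin{theorem}\label{Thm-Collar}
Assume (I) or (II), and let $\gamma\in\{0,\nu\}$.
\begin{itemize}
\item[(a)] Let $u$ be caloric in $O_{6\ell}$, and assume that its extension by zero to $t\leq0$ still solves the heat equation. Then $u(T)$ extends holomorphically to $\E_{\ell/2}(O)$, and
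$$
\norm{u(T)}_{\gamma,\ell/2}\lesssim N_\gamma(u;O_{6\ell}).
$$
\item[(b)] There is an open set $\mathcal T\subset\C^d$ containing $\partial O\cup O_{\ell/2}$ with the following property. Each holomorphic $F$ with $\norm{F}_{\gamma,3\ell}<\infty$ can be written on $O_{\ell/2}$ as $F=u(T)+H$, where $u$ is caloric in $O_\ell$, $H$ is holomorphic in $\mathcal T$, both depend linearly on $F$, and
$$
N_\gamma(u;O_\ell)+\norm{H}_{L^2(\mathcal T)}\lesssim\norm{F}_{\gamma,3\ell}.
$$
In case (II), $\mathcal T=\{\delta(x)<\ell/2,\ |y|^2<\varepsilon_0\varrho\ell/4\}$ for an absolute constant $\varepsilon_0>0$.
\end{itemize}
\end{theorem}

In case (II), the sets $\mathcal T$ exhaust $\C^d$ as $\ell\to\infty$. This will allow us to remove the remainder $H$.

The proof of Theorem \ref{Thm-Collar}, in Section \ref{Sec-Collar}, starts from the following fact. If a solution $u$ of the heat equation is holomorphic in $z$, then the Cauchy--Riemann equations give
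\begin{equation}\label{Ultra}
\partial_t|u|^2=\tfrac12\,\Box|u|^2,\qquad\hbox{ where }\ \Box=\Delta_x-\Delta_y .
\end{equation}
Since $|\nabla\delta|=1$, the hypersurface $|y|=\delta(x)$ is characteristic for $\Box$. The weight in \eqref{Def-Norm} is comparable to a progressing wave for $\Box$ carried by this hypersurface, so the associated energy can be estimated in both directions of time.

The link with the controls comes from the next lemma, proved in Section \ref{Sec-Duality} by standard real-variable arguments. For $\psi_0\in C_c^\infty(\Omega)$, we denote by $\psi$ the solution of the heat equation in $\Omega$ with initial datum $\psi_0$ and zero Dirichlet condition. We denote by $\Psi$ the solution in $\R^d$ with the same initial datum. Transposition means that
\begin{equation}\label{Transp}
\int_\Omega u(T)\,\psi_0\,dx=-\int_\Sigma v(T-t)\,\partial_n\psi(t)\,d\sigma\,dt .
\end{equation}

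\begin{lemma}\label{Lem-Duality}
Take $\delta=\delta_\Omega$ and $\Omega'=\{-\varrho/2<\delta<0\}$.
\begin{itemize}
\item[(i)] The solution of \eqref{Heat} satisfies $N_0(u;\Omega)\lesssim\norm{v}_{L^2(\Sigma)}$.
\item[(ii)] If $u$ is caloric in $\Omega$ and $N_0(u;\Omega)<\infty$, then $u(T)\in\RR$ and $\norm{u(T)}_\RR\lesssim N_0(u;\Omega)$.
\item[(iii)] For all $\psi_0\in C_c^\infty(\Omega)$,
$$
\norm{\partial_n\psi}_{L^2(\Sigma)}^2\lesssim\sum_{|\alpha|\leq m}\int_0^T\!\!\int_{\Omega'}|\partial^\alpha\Psi|^2\,|\delta|^{2m-3}\,dx\,dt .
$$
\end{itemize}
\end{lemma}

Square integrable controls therefore correspond to $\gamma=0$, whereas the space $\A(R)$ will correspond to $\gamma=\nu$. The integration in \eqref{Rep} accounts exactly for this difference. Indeed, if $x$ is at distance $r$ from $\partial\Omega$, the points $p$ for which $x$ is within $O(r)$ of the sphere $\partial B(c_p,\varrho)$ form a set of measure $\asymp r^\nu$.

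\medskip
\noindent{\bf Scientific context.} The first descriptions of reachable states were conditions on spectral coefficients \cite{FR,FCZ,EZ}. On an interval, Martin, Rosier and Rouchon \cite{MRR} showed that reachable states are holomorphic in the square, and \cite{DE} gave the almost converse statement. After the work of Hartmann, Kellay and Tucsnak \cite{HKT}, which builds on the half-line isometry of \cite{AHS}, the reachable set was identified with a sum of two Bergman spaces \cite{Orsoni,KNT}, and then with the Bergman space of the square \cite{HO}. The small-time cost of reaching these states is studied in \cite{Glass}.

For $d\geq2$, Strohmaier and Waters \cite{SW} proved that reachable states extend to $\E(\Omega)$. When $\Omega$ is a ball, they also proved that functions holomorphic near the closure of $\E(\Omega)$ are reachable. Ervedoza and Tendani-Soler \cite{ETS} extended these two inclusions, in the ball, to equations with lower order terms. We know of no earlier necessary and sufficient condition in terms of holomorphic functions for a general domain, even at the level of precision of Theorem \ref{Thm-Compact}. In dimension one, the invariance of the reachable set under small holomorphic potentials is proved in \cite{ELT}, and the quadratic potential is studied in \cite{HO2}.

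Several tools are borrowed. Solving the backward equation by a Wick rotation is the idea of \cite{SW}; here its center moves with the normal ray. The $\bar\partial$ equation was used to separate singularities of reachable states in \cite{Orsoni,HO}, and enlarging a pseudoconvex domain by small bumps is Grauert's classical method. Identities in the spirit of \eqref{Ultra} are familiar for the Segal--Bargmann transform \cite{Hall}. Our weights follow Hadamard's progressing wave construction, and the auxiliary weight of Section \ref{Sub-Forward} plays the role of the multiplier in Kato's local smoothing estimate. Using the reachable set as a state space for perturbation arguments comes from \cite{ELT}.

\medskip
\noindent{\bf Outline.} Lemma \ref{Lem-Duality} is proved in Section \ref{Sec-Duality} and Theorem \ref{Thm-Collar} in Section \ref{Sec-Collar}. We deduce Theorem \ref{Thm-Main} in Section \ref{Sec-Main} and Theorems \ref{Thm-Mod}--\ref{Thm-Potential} in Section \ref{Sec-Others}. Section \ref{Sec-Further} discusses controls supported in a part of the boundary and the questions left open.

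\section{Duality results}\label{Sec-Duality}

\subsection{Two classical estimates}

We write $G(t,z)=(4\pi t)^{-d/2}e^{-z^2/4t}$, and $G*S$ for the solution of $(\partial_t-\Delta)u=S$ in $\R^d$ with zero initial datum. We shall often apply Hardy's inequality
\begin{equation}\label{Hardy}
\int_0^r|g|^2s^b\,ds\leq C_{b,r}\int_0^r\big(|g|^2+|g'|^2\big)s^{b+2}\,ds,\qquad b>-1,
\end{equation}
along the normals to a smooth boundary. We also need a quantitative form of the holomorphic extension used in \cite{SW}.

\begin{lemma}\label{Lem-Interior}
Let $u$ solve the heat equation in $(t-r^2,t]\times B(x,r)$. Then $u(t)$ extends holomorphically to $\E(B(x,r))$. For $\vartheta<1$ and $|y|\leq\vartheta r$,
$$
|\partial^\alpha u(t,x+\ic y)|^2\leq C_{\alpha,\vartheta}\,r^{-d-2-2|\alpha|}\int_{t-r^2}^t\int_{B(x,r)}|u|^2 .
$$
\end{lemma}

\begin{proof}
By scaling, assume $r=t=1$ and $x=0$. Let $\vartheta<\vartheta'<1$. Let $\chi$ be a cut-off equal to $1$ on $[1/2,1]\times B(0,\vartheta')$ and to $0$ near the parabolic boundary. Then $\chi u=G*S$ with
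$$
S=(\partial_t\chi+\Delta\chi)u-2\operatorname{div}(u\nabla\chi).
$$
If $|\Re z|+|\Im z|\leq\vartheta$ and $(s,x')\in\operatorname{supp}S$, then either $s\leq1/2$ or $\Re(z-x')^2\geq(\vartheta'-\vartheta)^2$. In both cases $G(1-s,z-x')$ is bounded with all its derivatives, and the result follows.
\end{proof}

The sets $\E(B(x,r))$ are convex and invariant under conjugation, so these extensions agree on overlaps. A function caloric in an open set $D$ therefore extends to a smooth solution on $(0,T]\times\E(D)$ which is holomorphic in $z$.

\subsection{Proof of Lemma \ref{Lem-Duality}}

Let $\varphi$ solve $-\Delta\varphi=1$ in $\Omega$ with $\varphi=0$ on $\partial\Omega$. Then $\varphi\asymp\delta$, and $|\nabla\varphi|\asymp1$ near $\partial\Omega$. Let $u$ be caloric in $\Omega$, let $\tau>0$ be small, and set $\Omega^\tau=\{\varphi>\tau\}$. Multiplying the identity $\partial_t|u|^2=\Delta|u|^2-2|\nabla u|^2$ by $\varphi-\tau$ gives
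\begin{equation}\label{Green}
\frac{d}{dt}\int_{\Omega^\tau}|u|^2(\varphi-\tau)+2\int_{\Omega^\tau}|\nabla u|^2(\varphi-\tau)+\int_{\Omega^\tau}|u|^2=\int_{\partial\Omega^\tau}|u|^2|\nabla\varphi| .
\end{equation}

\emph{Proof of (i).} For $v\in C_c^\infty(\Sigma)$, the solution is smooth up to the boundary, and we integrate \eqref{Green} in time with $\tau=0$. The general case follows by density.

\emph{Proof of (ii).} Apply Lemma \ref{Lem-Interior} to $u$ and $\nabla u$ with $r=\min(\delta(x)/2,\sqrt T)$. Together with \eqref{Hardy} and Fubini's theorem, this yields
$$
\int_\Omega|u(T)|^2\delta\lesssim\int_\Omega\big(|u(T)|^2+|\nabla u(T)|^2\big)\delta^3\lesssim N_0(u;\Omega)^2 .
$$
Inequality \eqref{Hardy} also gives $\norm{u}_{L^2((0,T)\times\Omega)}\lesssim N_0(u;\Omega)$. Integrating \eqref{Green} over $(t_0,T)$ and letting $t_0\to0$, we obtain, uniformly in $\tau$,
\begin{equation}\label{Trace}
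\int_0^T\!\!\int_{\partial\Omega^\tau}|u|^2\lesssim N_0(u;\Omega)^2 .
\end{equation}

Let $\zeta(t)$ be smooth, equal to $0$ for $t\leq T/4$ and to $1$ for $t\geq T/2$. Set $\tilde\psi(t)=\psi(T-t)$, which is smooth on $[0,T]\times\overline\Omega$. For small $\tau$, Green's formula gives
$$
\int_\Omega u(T)\psi_0=\int_0^T\!\!\int_{\Omega^\tau}\zeta'u\tilde\psi+\int_0^T\!\!\int_{\partial\Omega^\tau}\zeta\,\big(\tilde\psi\,\partial_nu-u\,\partial_n\tilde\psi\big).
$$
On $\partial\Omega^\tau$ we have $\tilde\psi=O(\tau)$. Since $N_0(u;\Omega)<\infty$, the quantity $\tau^2\int_0^T\int_{\partial\Omega^\tau}|\nabla u|^2$ tends to $0$ along some sequence $\tau\to0$. Hence the term containing $\partial_nu$ disappears in the limit. For the other two terms, we use \eqref{Trace} and the observability inequality $\norm{\psi(T/2)}_{L^2}\lesssim\norm{\partial_n\psi}_{L^2(\Sigma)}$ of \cite{LR,FI}. We get
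$$
\Big|\int_\Omega u(T)\psi_0\Big|\lesssim N_0(u;\Omega)\,\norm{\partial_n\psi}_{L^2(\Sigma)} .
$$
The Hahn--Banach theorem now provides a control $v$ satisfying \eqref{Transp} for all $\psi_0$, with the required bound.

\emph{Proof of (iii).} In $\Omega$, the difference $\psi-\Psi$ is the single layer heat potential with density $g=\partial_n\psi$. The jump relation \cite[Chapter 5]{Friedman} gives $\frac12g-\mathcal Kg=\partial_n\Psi$ on $\Sigma$, where
$$
\mathcal Kg(t,p)=\int_0^t\!\!\int_{\partial\Omega}n(p)\cdot\nabla G(t-s,p-p')\,g(s,p')\,d\sigma(p')\,ds .
$$
Since $|n(p)\cdot(p-p')|\lesssim|p-p'|^2$, the inner integral defines an operator of norm $O((t-s)^{-1/2})$ on $L^2(\partial\Omega)$. Thus $\mathcal K$ has norm at most $1/4$ on $L^2(\Sigma,e^{-\lambda t}dt\,d\sigma)$ for large $\lambda$, and
$$
\norm{g}_{L^2(\Sigma)}\lesssim\norm{\nabla\Psi}_{L^2(\Sigma)} .
$$
Estimate \eqref{Trace} is valid in any smooth bounded open set. We apply it to $\nabla\Psi$ in $\Omega'$ and let $\tau\to0$:
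$$
\norm{\nabla\Psi}^2_{L^2(\Sigma)}\lesssim\sum_{|\alpha|\leq2}\int_0^T\!\!\int_{\Omega'}|\partial^\alpha\Psi|^2|\delta| .
$$
Applying \eqref{Hardy} $m-2$ times finishes the proof.\qed

\section{Proof of Theorem \ref{Thm-Collar}}\label{Sec-Collar}

\subsection{Strategy}

We first construct the weights. On $\{0\leq\delta\leq5\ell\}$, let $j$ be the smooth positive solution of the transport equation
$$
\nabla\delta\cdot\nabla j+\tfrac12(\Delta\delta)\,j=0,\qquad j=1\hbox{ on }\partial O .
$$
For $0<\tau<\ell/2$, set $\delta_\tau=\delta-\tau$ and $Q=\delta_\tau^2-|y|^2$. Define
$$
w_{a,\beta}=Q^a\,\delta_\tau^{-\beta}\,j\quad\hbox{ if }|y|<\delta_\tau(x),\qquad w_{a,\beta}=0\quad\hbox{ otherwise.}
$$
This function is $C^2$ when $a>2$ and $2a-\beta>2$. The parameter $\tau$ only serves to justify integrations by parts, and the constants in the energy estimates will not depend on it.

We have $|\nabla_xQ|^2-|\nabla_yQ|^2=4Q$ and $\Box Q=2+2d+2\delta_\tau\Delta\delta$. Hence, for any function $b(x)$,
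$$
\Box(Q^ab)=4aQ^{a-1}\Big(\delta_\tau\nabla\delta\cdot\nabla b+\big(a+\nu+\tfrac12\delta_\tau\Delta\delta\big)b\Big)+Q^a\Delta b .
$$
Taking $b=\delta_\tau^{-\beta}j$ and using the transport equation, we find
\begin{equation}\label{Box-w}
\Box w_{a,\beta}=\left(\frac{4a(a+\nu-\beta)}{Q}+\frac{\beta(\beta+1)}{\delta_\tau^2}+\frac{\Delta j}{j}\right)w_{a,\beta}.
\end{equation}
From now on,
$$
a=2m-\nu+\gamma,\qquad w=w_{a,a+\nu}.
$$
With this choice the first term in \eqref{Box-w} vanishes. Moreover $a-\nu>2$, and
\begin{equation}\label{Size-w}
w\asymp(\delta_\tau-|y|)_+^a\,\delta_\tau^{-\nu}\leq(\delta-|y|)_+^a\,\delta^{-\nu},\qquad|\nabla w|^2\lesssim w .
\end{equation}

Part (a) will follow from \eqref{Ultra} and \eqref{Box-w}. For part (b), we must also construct a backward solution to which the energy identity can be applied. We first modify $F$ so that it extends beyond $\E(O)$ at some distance from $\partial O$. Set
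$$
c=\varepsilon_0\,\mu\,\ell^2,\qquad\hbox{ where }\mu=1\hbox{ in case (I) and }\mu=\varrho/\ell\hbox{ in case (II).}
$$

\begin{proposition}\label{Prop-Split}
If the absolute constant $\varepsilon_0$ is small enough, there is an open set $\mathcal T\subset\{|y|^2<c/4\}$, of the form described in Theorem \ref{Thm-Collar}(b), with the following property. Each holomorphic $F$ with $\norm{F}_{\gamma,3\ell}<\infty$ can be written on $O_{\ell/2}$ as $F=F_1+h$, where $h$ is holomorphic in $\mathcal T$ and $F_1$ is holomorphic in
$$
\mathcal D=\E_{5\ell}(O)\cup\{3\ell<\delta(x)<5\ell,\ |y|^2<\delta(x)^2+c\}.
$$
Both functions depend linearly on $F$, and
$$
\norm{F_1}_{\gamma,4\ell}+\norm{F_1}_{L^2(\mathcal D\cap\{\delta>3\ell\})}+\norm{h}_{L^2(\mathcal T)}\lesssim\norm{F}_{\gamma,3\ell}.
$$
\end{proposition}

This extra room allows a Wick rotation. For $\xi\in\R^d$, $\kappa\in C_c^\infty(\R^d)$ and $F$ holomorphic near $\xi+\ic\operatorname{supp}\kappa$, define
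\begin{equation}\label{Def-W}
\W[F,\kappa](s,z,\xi)=\frac1{(4\pi s)^{d/2}}\int_{\R^d}\exp\left(\frac{(z-\xi-\ic\eta)^2}{4s}\right)F(\xi+\ic\eta)\,\kappa(\eta)\,d\eta,\qquad s>0 .
\end{equation}
This function is entire in $z$ and solves $\partial_s\W+\Delta_z\W=0$.

\begin{lemma}\label{Lem-Wick}
Let $z=x+\ic y$ and $\xi=x+\lambda e$, with $\lambda\geq0$ and $|e|=1$, and let $0<\vartheta<1$. Assume that $\kappa(\eta)=1$ for $|\eta-y|\leq\lambda/\vartheta$, and that $F$ is holomorphic near
$$
K=(\xi+\ic\operatorname{supp}\kappa)\cup\mathcal C,\qquad\hbox{ where }\ \mathcal C=\{x+re+\ic\eta,\ \vartheta|\eta-y|\leq r\leq\lambda\}.
$$
Then $|\W[F,\kappa](s,z,\xi)-F(z)|\leq C_{\vartheta,\kappa}\sqrt s\,\sup_K(|F|+|\nabla F|)$.
\end{lemma}

We now prove part (a), then these two statements, and finally part (b).

\subsection{Proof of Theorem \ref{Thm-Collar}(a)}\label{Sub-Forward}

Let $\tilde w=w_{a+1,a+\nu+2}=wQ/\delta_\tau^2$ and $\phi(y)=(\ell^2-|y|^2)_+^3$. One checks that $-\Delta\phi\lesssim\phi$. The functions $w$, $\tilde w$ and $\phi$ are nonincreasing in $|y|$, so $\nabla_y(w+M\tilde w)\cdot\nabla\phi\geq0$ for $M>0$. By \eqref{Box-w}, there is $C_0>1$, independent of $M$, such that
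$$
\Box\big((w+M\tilde w)\phi\big)\leq\frac{\phi\,w}{\delta_\tau^2}\left(C_0-4(a+1)M+C_0M\frac{Q}{\delta_\tau^2}\right).
$$
We take $M=C_0$. The bracket is then negative wherever $Q\leq\delta_\tau^2/C_0$.

Let $\chi(\delta)\geq0$ be a cut-off equal to $1$ for $\delta\leq2\ell$ and to $0$ for $\delta\geq5\ell/2$, and set $W=(w+M\tilde w)\phi\chi$. Where $\phi\neq0$ and $\chi$ is not locally constant, we have $|y|\leq\frac23\delta_\tau$. Since $a-\nu>2$, we conclude that, for some $\vartheta<1$,
$$
\Box W\lesssim\delta^{a-\nu-2}\,{\bf 1}_{\{|y|\leq\vartheta\delta,\ \delta<3\ell\}} .
$$

By Lemma \ref{Lem-Interior}, $u$ is holomorphic near the support of $W$. We apply \eqref{Ultra} to $\partial^\alpha u$ with $|\alpha|\leq m$, which vanishes at $t=0$, and obtain
$$
\int|\partial^\alpha u(T)|^2W\,dx\,dy\lesssim\int_0^T\!\!\int_{O_{3\ell}}\int_{|y|\leq\vartheta\delta}|\partial^\alpha u|^2\,\delta^{a-\nu-2}\,dy\,dx\,dt .
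$$
We bound the integrand by Lemma \ref{Lem-Interior} with $r=\sqrt\vartheta\,\delta(x)$, applied to $u$ if $\alpha=0$ and to $\nabla u$ otherwise. On $B(x,r)$, the function $\delta$ is comparable to $\delta(x)$. By Fubini's theorem, the right-hand side is at most a constant times
$$
\int_0^T\!\!\int_{O_{6\ell}}\big(|u|^2+|\nabla u|^2\big)\,\delta^{\,a-\nu-2+d-2(m-1)}\,dx\,dt=N_\gamma(u;O_{6\ell})^2 .
$$
On $\E_{\ell/2}(O)$ we have $W\gtrsim w$. Letting $\tau\to0$, we conclude by \eqref{Size-w} and Fatou's lemma.\qed

\subsection{Proof of Proposition \ref{Prop-Split}}

We use two published results.
\begin{itemize}
\item Let $\mathcal V\subset\C^d$ be a bounded pseudoconvex domain with smooth boundary, and let $s\geq0$. There is a bounded linear operator which maps each $\bar\partial$-closed $(0,1)$-form $\omega$ with coefficients in $H^s(\mathcal V)$ to a solution $h\in H^s(\mathcal V)$ of $\bar\partial h=\omega$. This is Kohn's theorem \cite{Kohn}, see also \cite[Section 6.1]{CS}.
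\item Let $D\subset\C^d$ be a bounded Lipschitz domain, and let $0\leq s<m$. For $F$ holomorphic in $D$,
\begin{equation}\label{JK}
\norm{F}_{H^s(D)}^2\asymp\sum_{|\alpha|\leq m}\int_D|\partial^\alpha F|^2\operatorname{dist}(\cdot,\partial D)^{2m-2s}.
\end{equation}
With $\lfloor s\rfloor+1$ derivatives, this is \cite[Theorem 4.2]{JK}, which holds for harmonic functions. Cauchy's estimates and Hardy's inequality allow one to pass to $m$ derivatives.
\end{itemize}

\emph{Step 1: a pseudoconvex domain.} Fix a smooth $\theta:\R\to[0,1]$, equal to $0$ on $[1,2]$ and to $1$ outside $(1/2,3)$. Set
$$
g(r)=r^2+c\,\theta(r/\ell),\qquad0\leq r\leq5\ell .
$$
We continue $g$ smoothly to $[5\ell,6\ell]$, with $g''\leq2$, so that it is positive except for a simple zero at $6\ell$. The continuation to $r<0$ depends on the geometry.

In case (I), we continue $g$ in the same way to $[-\ell,0]$, with a simple zero at $-\ell$. We choose both continuations so that $\ell^{-2}g(\ell\,\cdot)$ does not depend on $\ell$, and we set $I=(-\ell,6\ell)$.

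In case (II), we require $g'(r)=2r\,k(r)$ for $r\leq0$, where $k$ is smooth and nondecreasing, equal to $0$ for $r\leq-\varrho/2$ and to $1$ near $0$. Then $g\geq c$, $g'\leq0$ and $g''\leq2$ for $r\leq0$. We set $I=(-\infty,6\ell)$.

In both cases,
$$
\mathcal V=\{x+\ic y,\ \delta(x)\in I,\ |y|^2<g(\delta(x))\}
$$
is a bounded open set with smooth boundary. It contains $\mathcal D$, and it coincides with $\E(O)$ over $\{\ell\leq\delta\leq2\ell\}$.

We claim that $\mathcal V$ is pseudoconvex. This is clear where $g\circ\delta$ is locally constant. Elsewhere, write $V\in\C^d$ as $V=V_n\nabla\delta+V'$ with $V'\cdot\nabla\delta=0$. Twice the complex Hessian of $|y|^2-g(\delta)$ is
$$
\mathcal L(V)=\Big(1-\frac{g''}2\Big)|V_n|^2+\Big[\,|V'|^2-\frac{g'}2\,\nabla^2\delta(V',\overline{V'})\Big].
$$
The square bracket is at least $\mu|V'|^2/14$. In case (I), this holds for small $\ell$ because $g'=O(\ell)$. In case (II), convexity gives $0\leq\nabla^2\delta\leq(\varrho+\delta)^{-1}$, so the bound is clear if $g'\leq0$. If $g'>0$, then $\delta\geq0$ and $g'\leq2\delta+\varrho$ for small $\varepsilon_0$, whence
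$$
1-\frac{g'}{2(\varrho+\delta)}\geq\frac{\varrho}{2(\varrho+\delta)}\geq\frac{\mu}{14}.
$$
Thus $\mathcal L\geq0$ wherever $g''\leq2$, which leaves only the region $\ell/2\leq\delta\leq3\ell$. There we have $g''=2+O(\varepsilon_0\mu)$ with an absolute constant, and $\sqrt g\leq g'$ for small $\varepsilon_0$. A complex tangent vector satisfies
$$
\big(g'/2+\ic\,y\cdot\nabla\delta\big)V_n=-\ic\,y\cdot V',\qquad\hbox{ with }|y|=\sqrt g .
$$
Hence $|V_n|\leq2|V'|$, and $\mathcal L(V)\geq\mu\,(1/14-O(\varepsilon_0))|V'|^2\geq0$. This proves the claim.

\emph{Step 2: the decomposition.} Let $s=(\nu-\gamma)/2\geq0$, so that $a=2m-2s$. By \eqref{JK}, the norm of $F$ in $H^s(\E_{3\ell}(O)\cap\{\delta>\ell/4\})$ is $\lesssim\norm{F}_{\gamma,3\ell}$.

Let $\chi(\delta)$ be a cut-off equal to $1$ for $\delta\leq4\ell/3$ and to $0$ for $\delta\geq5\ell/3$. The form $F\bar\partial\chi$, extended by zero, is $\bar\partial$-closed on $\mathcal V$ and has coefficients in $H^s(\mathcal V)$. Kohn's theorem, applied on each component of $\mathcal V$, gives $h$ with
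$$
\bar\partial h=F\bar\partial\chi,\qquad\norm{h}_{H^s(\mathcal V)}\lesssim\norm{F}_{\gamma,3\ell}.
$$
Then $F_1=\chi F-h$ is holomorphic in $\mathcal D$, and $h$ is holomorphic in $\mathcal V\cap\{\delta<\ell\}$. We set
$$
\mathcal T=\mathcal V\cap\{\delta<\ell/2,\ |y|^2<c/4\},
$$
which has the announced form.

Only the bound on $\norm{F_1}_{\gamma,4\ell}$ remains. The part of this norm over $\{\delta\geq\ell/3\}$ is controlled by \eqref{JK} on $\E_{5\ell}(O)\cap\{\delta>\ell/4\}$. On $\E_{\ell/3}(O)$ we have $F_1=F-h$. This set is relatively compact in $\mathcal V\cap\{\delta<\ell\}$, so Cauchy's estimates control the derivatives of $h$ there.\qed

\subsection{Proof of Lemma \ref{Lem-Wick}}

In \eqref{Def-W}, we replace the point $\xi+\ic\eta$ by
$$
\zeta(\eta)=x+\min(\lambda,\vartheta|\eta-y|)\,e+\ic\eta .
$$
The deformation takes place in $\mathcal C$, where $\kappa=1$. It is justified by Cauchy's theorem in the single variable $\zeta\cdot e$, and it introduces a Jacobian of modulus at most $2$. On the new contour,
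$$
\Re(z-\zeta(\eta))^2\leq-(1-\vartheta^2)|\eta-y|^2 .
$$
The same deformation with $F=\kappa=1$ shows that the new kernel has integral $1$. Finally, $\eta\mapsto F(\zeta(\eta))\kappa(\eta)$ takes the value $F(z)$ at $\eta=y$, and its Lipschitz constant is at most $C_\kappa\sup_K(|F|+|\nabla F|)$. The estimate follows.\qed

\subsection{Proof of Theorem \ref{Thm-Collar}(b)}

The construction below is linear in $F$, so we may assume $\norm{F}_{\gamma,3\ell}\leq1$. Let $F_1$ and $h$ be given by Proposition \ref{Prop-Split}.

\emph{Step 1: an approximate backward solution.} Set $L=(16\ell^2+c/2)^{1/2}$. Choose $\kappa$ supported in $\{|\eta|^2<16\ell^2+c\}$ and equal to $1$ for $|\eta|\leq L$. The normal ray through $x$ meets $\{\delta=4\ell\}$ at the point $X(x)=x+(4\ell-\delta(x))\nabla\delta(x)$. For $0<s\leq T$ and $|y|\leq\delta(x)\leq4\ell$, define
$$
U_\alpha(s,x,y)=\W[\partial^\alpha F_1,\kappa](s,x+\ic y,X(x)).
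$$
We call a function \emph{negligible} if it, and each of its derivatives in $(x,y)$, is bounded for some $k$ by a constant times
\begin{equation}\label{Negl}
s^{-k}\exp\left(\frac{(4\ell-\delta)^2-(L-|y|)^2}{4s}\right).
\end{equation}
The numerator in \eqref{Negl} is at most $-(L-4\ell)^2$, so negligible functions are bounded. For $y=0$, the numerator is at most $-c/2$.

The derivatives of $\kappa$ are supported in $\{|\eta|\geq L\}$. Replacing $\kappa$ by one of them in the definition of $U_\alpha$ therefore gives a negligible function. On the other hand, integration by parts in $\eta$ gives
$$
\partial_{\xi_i}\W[F,\kappa]=\ic\,\W[F,\partial_i\kappa],\qquad
\partial_{z_i}\W[F,\kappa]=\W[\partial_iF,\kappa]-\ic\,\W[F,\partial_i\kappa].
$$
Consequently, modulo negligible functions,
\begin{equation}\label{Almost}
\partial_{x_i}U_\alpha\equiv U_{\alpha+e_i},\qquad
\partial_{y_i}U_\alpha\equiv\ic\,U_{\alpha+e_i},\qquad
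\partial_sU_\alpha\equiv-\sum_iU_{\alpha+2e_i}.
\end{equation}

\emph{Step 2: initial and lateral values.} We apply Lemma \ref{Lem-Wick} twice, with $e=\nabla\delta(x)$ and $\lambda=4\ell-\delta(x)$. Note that $\delta(x+re)=\delta(x)+r$ for $0\leq r\leq\lambda$.

First, suppose that $|y|\leq\delta(x)-\tau$, and choose $\vartheta$ with $4\ell(1/\vartheta-1)=\tau/2$. On $\mathcal C$ we have
$$
|\eta|\leq|y|+r/\vartheta\leq\delta(x+re)-\tau/2<L .
$$
So $\mathcal C$ stays in a fixed compact subset of $\mathcal D$, and
\begin{equation}\label{Initial}
U_\alpha(s)\to\partial^\alpha F_1\quad\hbox{ as }s\to0,\hbox{ uniformly on }\{|y|\leq\delta-\tau,\ \delta\leq4\ell\}.
\end{equation}

Second, fix $\epsilon\in(0,\ell)$ with $(4\ell+2\epsilon)^2<(4\ell-\epsilon)^2+c/2$. Suppose that $\delta(x)\geq4\ell-\epsilon$, and choose $\vartheta=1/2$. On $\mathcal C$ we have $|\eta|\leq4\ell+2\epsilon<L$, so $\mathcal C$ stays in a fixed compact subset of $\mathcal D\cap\{\delta>3\ell\}$. Therefore
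\begin{equation}\label{Lateral}
|U_\alpha|\lesssim1\quad\hbox{ for }0<s\leq T,\ \ 4\ell-\epsilon\leq\delta\leq4\ell,\ \ |y|\leq\delta .
\end{equation}

\emph{Step 3: the energy estimate.} Let $U=U_\alpha$ with $|\alpha|\leq m$. By \eqref{Almost}, there are negligible functions $\mathfrak r_0$ and $\mathfrak r_1$ such that
\begin{equation}\label{Ultra-Back}
\partial_s|U|^2=-\tfrac12\Box|U|^2+\Re\big(\mathfrak r_0\overline U+\mathfrak r_1\cdot\nabla_{x,y}\overline U\big).
\end{equation}
Let $\chi(\delta)\geq0$ be a cut-off equal to $1$ for $\delta\leq4\ell-\epsilon$ and to $0$ for $\delta\geq4\ell-\epsilon/2$. Set
$$
E(s)=\int|U|^2w\chi\,dx\,dy .
$$
We multiply \eqref{Ultra-Back} by $w\chi$ and move all derivatives off $U$ by integration by parts. By \eqref{Lateral}, the terms containing a derivative of $\chi$ are $O(1)$. The remaining error terms are bounded by $C\int|U|\chi\,(w+|\nabla w|)$, which is $\lesssim E+1$ by \eqref{Size-w}. Using \eqref{Box-w} with $\beta=a+\nu$, we obtain
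$$
E'(s)+\int|U|^2\,\frac{w\chi}{\delta_\tau^2}\,dx\,dy\leq C\,(E(s)+1).
$$
By \eqref{Initial} and \eqref{Size-w}, we have $E(0^+)\lesssim\norm{F_1}_{\gamma,4\ell}^2\lesssim1$. We apply Gronwall's lemma and let $\tau\to0$. In particular,
\begin{equation}\label{Bulk}
\int_0^T\!\!\int_{O_{2\ell}}\int_{|y|<\delta/2}|U_\alpha|^2\,\delta^{a-\nu-2}\,dy\,dx\,ds\lesssim1 .
\end{equation}

\emph{Step 4: return to the real domain.} By \eqref{Almost}, $(\Delta_x+\Delta_y)U_\alpha$ is bounded. The interior estimate for the Poisson equation gives, for $x\in O_\ell$,
$$
|U_\alpha(s,x,0)|^2\lesssim1+\delta(x)^{-2d}\int_{\{z\in\C^d,\ |z-x|<\delta(x)/4\}}|U_\alpha(s)|^2 .
$$
Set $u_1(t,x)=U_0(T-t,x,0)$. By \eqref{Almost}, $\partial^\alpha u_1$ differs from $U_\alpha(T-t,x,0)$ by a bounded function. Since $a-\nu-2+d=2m-1+\gamma$, estimate \eqref{Bulk} and Fubini's theorem give
$$
\sum_{|\alpha|\leq m}\int_0^T\!\!\int_{O_\ell}|\partial^\alpha u_1|^2\,\delta^{2m-1+\gamma}\,dx\,dt\lesssim1 .
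$$
Applying \eqref{Hardy} $m-1$ times yields $N_\gamma(u_1;O_\ell)\lesssim1$. By \eqref{Initial}, $u_1$ is continuous up to $t=T$, with $u_1(T)=F_1$.

Finally, let $S=(\partial_t-\Delta)u_1$ on $O_\ell$, extended by zero. By \eqref{Almost} and \eqref{Negl},
$$
|S(t,x)|\lesssim e^{-c/(9(T-t))} .
$$
The function $u_2=G*S$ and its gradient are bounded. Since $|G(s,x+\ic y)|=G(s,x)e^{|y|^2/4s}$, the function $u_2(T)$ is holomorphic and bounded on $\{|y|^2<c/4\}$. The functions $u=u_1-u_2$ and $H=h+u_2(T)$ have all the required properties.\qed

\section{Proof of Theorem \ref{Thm-Main}}\label{Sec-Main}

\subsection{Strategy}

We first remove the remainder from Theorem \ref{Thm-Collar}(b) outside a convex body.

\begin{proposition}\label{Prop-Convex}
Let $O$ be as in (II), and let $\gamma\in\{0,\nu\}$ and $r>0$. There is $r'>r$ such that each holomorphic $F$ with $\norm{F}_{\gamma,r'}<\infty$ coincides on $O_r$ with $u_F(T)$, where $u_F$ is caloric in $O_r$, depends linearly on $F$, and satisfies
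$$
N_\gamma(u_F;O_r)\lesssim\norm{F}_{\gamma,r'}.
$$
\end{proposition}

\begin{proof}
Choose $r_1$ with $\{\delta\leq r\}\subset B(0,r_1)$. Take $\ell\geq\max(2r,\varrho)$ so large that $\mathcal T$ contains $\{|x|\leq3r_1,\ |y|\leq3r_1\}$. Set $r'=3\ell$, and write $F=u(T)+H$ by Theorem \ref{Thm-Collar}(b).

Let $\kappa\in C_c^\infty(B(0,3r_1))$ be equal to $1$ for $|\eta|\leq2r_1$. The function $u_H(t,x)=\W[H,\kappa](T-t,x,0)$ solves the heat equation for $t<T$. By Lemma \ref{Lem-Wick} with $\vartheta=3/4$, it is bounded by $C\norm{H}_{L^2(\mathcal T)}$ on $(-T,T)\times B(0,3r_1/2)$, and its final value there is $H$. Lemma \ref{Lem-Interior} gives the same bound for $\nabla u_H$ on $(0,T)\times B(0,r_1)$. We take $u_F=u+u_H$.
\end{proof}

When $O=\{|x|>\varrho\}$, we have $\E_r(O)=\mathcal U(r)$, and for $\gamma=\nu$ the derivatives in \eqref{Def-Norm} can be dropped.

\begin{lemma}\label{Lem-Norms}
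For $O=\{|x|>\varrho\}$ and $r>0$, we have $\norm{F}_{\A(r)}\lesssim\norm{F}_{\nu,r}\lesssim\norm{F}_{\A(2r)}$.
\end{lemma}

\begin{proof}
The second inequality follows from Fubini's theorem and Cauchy's estimates on balls of radius $(\delta-|y|)/4$. On such a ball, both $\delta$ and $\delta-|y|$ are comparable to their values at the center.

For the first inequality, it suffices to apply the following estimate with $b=0,2,\dots,2m-2$:
$$
\int_{\mathcal U(r)}|F|^2(\delta-|y|)^b\delta^{-\nu}\lesssim\int_{\mathcal U(r)}\big(|F|^2+|\nabla F|^2\big)(\delta-|y|)^{b+2}\delta^{-\nu}.
$$
To prove it, write $x=(\varrho+\delta)\omega$ and $y=\delta\eta$, with $|\omega|=1$ and $|\eta|<1$. The measure on the left is comparable to $\delta^{b+d-\nu}(1-|\eta|)^b\,d\delta\,d\eta\,d\omega$. Inequality \eqref{Hardy} in the variable $1-|\eta|$ replaces $|F|^2(1-|\eta|)^b$ by $(|F|^2+\delta^2|\nabla F|^2)(1-|\eta|)^{b+2}$. We then apply \eqref{Hardy} in the variable $\delta$ to the term $|F|^2$.
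\end{proof}

In the rest of this section, we write $\delta_p(x)=|x-c_p|-\varrho$. Let $r'$ be given by Proposition \ref{Prop-Convex} for $O=\{|x|>\varrho\}$, $\gamma=\nu$ and $r=2\operatorname{diam}\Omega$. We set $R_0=2r'$ and fix $R\geq R_0$.

\subsection{Functions of the form \eqref{Rep} are reachable}

Let $x\in\Omega$. Since $B(c_p,\varrho)$ does not meet $\Omega$, we have $\delta_p(x)\geq\delta_\Omega(x)$. The choice of $\varrho$ gives $|x-p|^2\geq4\varrho\,n(p)\cdot(x-p)$, so that
$$
|x-c_p|^2-\varrho^2=|x-p|^2-2\varrho\,n(p)\cdot(x-p)\geq\tfrac12|x-p|^2 .
$$
Thus $\delta_p(x)\gtrsim\delta_\Omega(x)+|x-p|^2$. As $\partial\Omega$ has dimension $2\nu$, it follows that
\begin{equation}\label{Average}
\int_{\partial\Omega}\delta_p(x)^{-1-\nu}\,d\sigma(p)\lesssim\delta_\Omega(x)^{-1}.
\end{equation}

Let $f$ be given by \eqref{Rep}. Using Proposition \ref{Prop-Convex} and Lemma \ref{Lem-Norms}, set
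$$
u_p(t,x)=u_{F(p)}(t,x-c_p),\qquad u=\int_{\partial\Omega}u_p\,d\sigma(p).
$$
By Lemma \ref{Lem-Interior}, the integral converges with all its derivatives, locally uniformly on $(0,T]\times\Omega$. So $u$ is caloric in $\Omega$ and $u(T)=f$. The Cauchy--Schwarz inequality and \eqref{Average} give
$$
\big(|u|^2+|\nabla u|^2\big)\,\delta_\Omega\lesssim\int_{\partial\Omega}\big(|u_p|^2+|\nabla u_p|^2\big)\,\delta_p^{1+\nu}\,d\sigma(p).
$$
Integrating over $(0,T)\times\Omega$, we find $N_0(u;\Omega)\lesssim\norm{F}_{L^2(\partial\Omega;\A(R))}$. By Lemma \ref{Lem-Duality}(ii), $f\in\RR$ and $\norm{f}_\RR\lesssim\norm{F}_{L^2(\partial\Omega;\A(R))}$.

\subsection{Reachable states have the form \eqref{Rep}}

For $\psi_0\in C_c^\infty(\Omega)$, let $[\psi_0]_p$ be the norm of the linear form
$$
F\in\A(R)\longmapsto\int_\Omega\psi_0(x)F(x-c_p)\,dx .
$$
We shall prove that
\begin{equation}\label{Dual-Goal}
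\norm{\partial_n\psi}_{L^2(\Sigma)}^2\lesssim\int_{\partial\Omega}[\psi_0]_p^2\,d\sigma(p).
\end{equation}
This is enough. Indeed, if $f\in\RR$, then \eqref{Transp} and \eqref{Dual-Goal} give
$$
\Big|\int_\Omega f\psi_0\Big|\lesssim\norm{f}_\RR\Big(\int_{\partial\Omega}[\psi_0]_p^2\,d\sigma(p)\Big)^{1/2}.
$$
The last factor is the norm of the image of $\psi_0$ under the transpose of the map \eqref{Rep}. By the Hahn--Banach theorem, there is $F$ satisfying \eqref{Rep} with $\norm{F}_{L^2(\partial\Omega;\A(R))}\lesssim\norm{f}_\RR$.

\emph{Step 1: sources in one ball.} Take $O=\{|x|>\varrho\}$, so that $\delta(x)=|x|-\varrho$, and let $\ell=\max(2R,\varrho)$. Set
$$
b_1=\frac{1+\nu}2,\qquad b_2=m-1-b_1>0 .
$$
Let $S\in C_c^\infty((0,T)\times B(0,\varrho))$ and $|\alpha|\leq m$, and consider $u=\partial^\alpha(G*S)$. For $k\leq m+1$ and $x$ in a bounded set,
$$
\int_0^T|\nabla^kG(t,x)|\,dt\lesssim|x|^{1-d-m}.
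$$
Young's inequality in time then gives, for $x\in O_{6\ell}$,
$$
\delta(x)^{b_1}\norm{(u,\nabla u)(\cdot,x)}_{L^2(0,T)}\lesssim\int_{|x'|<\varrho}\frac{\delta(x)^{b_1}|\delta(x')|^{b_2}}{|x-x'|^{d+b_1+b_2}}\cdot\frac{\norm{S(\cdot,x')}_{L^2(0,T)}}{|\delta(x')|^{b_2}}\,dx' .
$$
Since $|x-x'|\geq\max(\delta(x),|\delta(x')|)$, the first fraction has uniformly bounded integrals in $x$ and in $x'$. Lemma \ref{Lem-Norms}, Theorem \ref{Thm-Collar}(a) and Schur's test give
$$
\norm{u(T)}_{\A(R)}^2\lesssim N_\nu(u;O_{6\ell})^2\lesssim\int_0^T\!\!\int_{B(0,\varrho)}|S|^2|\delta|^{-2b_2}.
$$
On the other hand,
$$
\int_\Omega\psi_0(x)\,u(T,x-c_p)\,dx=(-1)^{|\alpha|}\int_0^T\!\!\int_{B(0,\varrho)}S(T-t,x')\,\partial^\alpha\Psi(t,x'+c_p)\,dx'\,dt .
$$
We take the supremum over $S$. Since $2b_2=2m-3-\nu$, we obtain, uniformly in $p$,
\begin{equation}\label{One-Ball}
\sum_{|\alpha|\leq m}\int_0^T\!\!\int_{B(c_p,\varrho)}|\partial^\alpha\Psi|^2\,|\delta_p|^{2m-3-\nu}\,dx\,dt\lesssim[\psi_0]_p^2 .
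\end{equation}

\emph{Step 2: integration over the boundary.} Let $x=p_0+r\,n(p_0)\in\Omega'$, where $p_0\in\partial\Omega$ and $0<r<\varrho/2$. The function $p\mapsto\delta_p(x)$ is smooth near $p_0$, uniformly in $x$, and equals $-r$ at $p_0$. It has a critical point there, because $x-c_{p_0}$ is normal to $\partial\Omega$ while the differential of $p\mapsto c_p$ is tangential. Hence $\delta_p(x)\leq-r+C|p-p_0|^2$ near $p_0$. In particular, $\delta_p(x)\leq-r/2$ on a set of points $p$ of measure $\gtrsim r^\nu$, and
$$
\int_{\partial\Omega}{\bf 1}_{B(c_p,\varrho)}(x)\,|\delta_p(x)|^{2m-3-\nu}\,d\sigma(p)\gtrsim r^{2m-3}.
$$
Integrating \eqref{One-Ball} in $p$ and applying Lemma \ref{Lem-Duality}(iii), we get \eqref{Dual-Goal}. Theorem \ref{Thm-Main} is proved.\qed

\section{Proofs of Theorems \ref{Thm-Mod}, \ref{Thm-Compact} and \ref{Thm-Potential}}\label{Sec-Others}

\subsection{Proof of Theorem \ref{Thm-Mod}}

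We use Theorem \ref{Thm-Collar} in case (I), with $\gamma=0$. The inclusion $\RR\subset\mathscr B_r$ follows from Lemma \ref{Lem-Interior}, Lemma \ref{Lem-Duality}(i) and part (a).

Conversely, let $f\in\mathscr B_r$. Apply part (b) with a small $\ell\leq r/3$, so that $f=u(T)+H$ on $\Omega_{\ell/2}$. Let $\chi(\delta)$ be a cut-off equal to $1$ near $\partial\Omega$ and to $0$ for $\delta\geq\ell/4$. On $(0,T)\times\Omega$, the source $S=(\partial_t-\Delta)(\chi u)$ is square integrable and vanishes near $\partial\Omega$. We extend it by zero.

The function $\tilde u=\chi u-G*S$ is caloric in $\Omega$, and $N_0(\tilde u;\Omega)<\infty$. By Lemma \ref{Lem-Duality}(ii), $\tilde u(T)\in\RR$. The difference $f-\tilde u(T)$ is analytic in $\Omega$. Near $\partial\Omega$ it equals $H+(G*S)(T)$, which is analytic across $\partial\Omega$. Hence $f\in\RR+C^\omega(\overline\Omega)$.

Finally, each element of $C^\omega(\overline\Omega)$ belongs to $\mathscr B_r$ for small $r$. This gives the last assertion.\qed

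\subsection{Proof of Theorem \ref{Thm-Compact}}

Assume (i). Let $\chi$ be a spatial cut-off equal to $1$ near $K$ and supported where $u$ is defined. Then $\chi u=G*S$, where $S$ is bounded and its spatial support is a compact set disjoint from $K$. A partition of unity gives $S=S_1+\dots+S_J$, with $S_j$ supported in a closed ball $C_j$ disjoint from $K$. For $x'\in C_j$,
$$
\Re(z-x')^2\geq\operatorname{dist}(x,C_j)^2-|y|^2 .
$$
So $f_j=(G*S_j)(T)$ is holomorphic in $\{|y|<\operatorname{dist}(x,C_j)\}$. This proves (ii), which clearly implies (iii).

Assume (iii). Each $C_j$ lies in the interior of a smooth compact convex body disjoint from $K$. Let $O^j$ be the complement of this body. For each $r'$, the set $\E_{r'}(O^j)$ is relatively compact in the domain of $f_j$, so Proposition \ref{Prop-Convex} applies to $f_j$. Summing over $j$, we obtain a function caloric near $K$ with final value $f$.

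We now apply Lemma \ref{Lem-Duality}(ii), on the time interval $(T/2,T)$, in each component of a smaller smooth neighborhood of $K$. This gives a solution with the same final value which vanishes at $t=T/2$. Extending it by zero proves (i).\qed

\subsection{Proof of Theorem \ref{Thm-Potential}}

Let $q_0\in H^\infty(\mathbb B)$. Multiplying \eqref{Rep} by $q_0$ amounts to replacing $F(p)$ by $q_0(\cdot+c_p)F(p)$. By Theorem \ref{Thm-Main},
\begin{equation}\label{Mult}
\norm{q_0f}_\RR\lesssim\norm{q_0}_{H^\infty(\mathbb B)}\norm{f}_\RR .
\end{equation}

For $f\in\RR$, let $Vf\in L^2(\Sigma)$ be the control of least norm, extended by zero outside $(0,T)$. The map $V$ is a linear isometry. For $|s|\leq T$, let $P(s)f$ be the state at time $T+s$ produced by the control $Vf$. Then $P(0)$ is the identity, and $P(s)$ is the Dirichlet heat semigroup for $s\geq0$.

The state $P(s)f$ is also produced at time $2T$ by a translate of $Vf$. Translations are continuous in $L^2$, and $\RR$ does not depend on the time horizon. Hence the operators $P(s)$ are uniformly bounded and strongly continuous on $\RR$. For the same reason, the solution $u^v$ of \eqref{Heat} belongs to $C([0,T];\RR)$.

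The equation with potential is null-controllable in any time \cite{FI}, so its reachable set $\RR_q$ does not depend on the initial datum. Its solution with control $v$ and zero initial datum is the unique solution in $C([0,T];H^{-1}(\Omega))$ of
$$
u(t)=u^v(t)+\int_0^te^{(t-s)\Delta}\,q(s)u(s)\,ds .
$$
By \eqref{Mult}, Picard iteration solves this Volterra equation in $C([0,T];\RR)$. Thus $\RR_q\subset\RR$.

Conversely, let $f\in\RR$. Picard iteration also gives a solution $u\in C([0,T];\RR)$ of
$$
u(t)=P(t-T)f-\int_t^TP(t-s)\,q(s)u(s)\,ds .
$$
For $g\in\RR$, the function $t\mapsto P(t-s)g$ solves the heat equation on $(0,s)$, with boundary value $(Vg)(T+t-s)$ and final value $g$. By Duhamel's principle, $u$ solves $\partial_tu-\Delta u=qu$ with boundary value
$$
v(t)=(Vf)(t)-\int_t^TV\big(q(s)u(s)\big)(T+t-s)\,ds .
$$
Minkowski's inequality shows that $v\in L^2(\Sigma)$. Since $u(T)=f$, we have $f\in\RR_q$.\qed

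\section{Further comments}\label{Sec-Further}

\subsection{Controls acting on a part of the boundary}

Let $\Gamma\subset\partial\Omega$ be open, and let $\RR_\Gamma\subset\RR$ be the set of states reached by controls vanishing outside $\Gamma$. Theorem \ref{Thm-Mod} also determines the singularities of these states along $\Gamma$, with no geometric condition on $\Gamma$.

\begin{theorem}\label{Thm-Partial}
For small $r>0$, we have $\RR_\Gamma\subset\mathscr B_r$. Conversely, for each $f\in\mathscr B_r$ and each compact set $K\subset\Gamma$, there is $g\in\RR_\Gamma$ such that $f-g$ extends analytically across $K$.
\end{theorem}

\begin{proof}
By Theorem \ref{Thm-Mod}, it suffices to prove the second assertion when $f=u(T)$ and $u$ solves \eqref{Heat}. Choose a smooth bounded domain $\widetilde\Omega\supset\Omega\cup K$ with $\partial\Omega\setminus\Gamma\subset\partial\widetilde\Omega$. Let $\chi\in C_c^\infty(\widetilde\Omega)$ be equal to $1$ near $K$. Let $u_1\in L^2(0,T;H^1_0(\widetilde\Omega))$ solve
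$$
(\partial_t-\Delta)u_1={\bf 1}_\Omega u\,\Delta\chi-2\operatorname{div}({\bf 1}_\Omega u\nabla\chi),\qquad u_1(0)=0 .
$$
Then $\chi u-u_1$ solves \eqref{Heat} with the control $\chi v-u_1|_\Sigma\in L^2(\Sigma)$, which vanishes outside $\Gamma$. Let $g$ be its final value. Near $K$, we have $f-g=u_1(T)$, and $u_1$ is caloric in a full neighborhood of $K$.
\end{proof}

\subsection{What remains open}

The condition in Theorem \ref{Thm-Main} asks for the existence of a decomposition, as do those of \cite{Orsoni,KNT}. In dimension one, the separation of singularities theorem of \cite{HO} turns it into the finiteness of one integral of $f$. In several variables, separation of singularities can fail, because a union of domains of holomorphy need not be a domain of holomorphy. We obtain a single integral condition only modulo $C^\omega(\overline\Omega)$, since the backward estimate of Section \ref{Sec-Collar} stops before the cut locus of $\partial\Omega$. For the analytic remainder, our criterion is still \eqref{Rep}.

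Theorem \ref{Thm-Partial} is local. A global description of $\RR_\Gamma$ would have to account for reflections on $\partial\Omega\setminus\Gamma$, and we do not give one.

\end{document}
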